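# The converse of the Aldous–Duquesne theorem, and the height of random trees with any degree sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that aperiodic simply generated trees, and in particular size-conditioned Galton–Watson trees, have a nontrivial scaling limit only under the hypothesis of Duquesne's theorem. So the stable trees are their only scaling limits. No criticality, moment or regularity assumption is made. We also determine exactly when these trees can be rescaled to be tight with nontrivial limit points. For uniform trees with prescribed degrees, we find the expected height up to universal constants, and a necessary and sufficient condition for Gromov–Hausdorff convergence.

## 1. Results

Trees are rooted and carry the graph distance, and $T/b$ is $T$ with distances divided by $b$. Convergence and tightness of trees refer to their laws, for the rooted Gromov–Hausdorff (GH) topology on compact spaces. A random space is *trivial* if it is almost surely a point. We write Ht for the height and Wd for the size of the largest generation. The notation $X_n\asymp_P X_n'$ means that both ratios are tight.

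### 1.1 Conditioned Galton–Watson trees

Let $w=(w_k)_{k\ge0}$ be nonnegative weights with $w_0>0$ and $w_k>0$ for some $k\ge2$. As in [9], assume aperiodicity: $\gcd\{k:w_k>0\}=1$. Put $\Phi(y)=\sum w_ky^k$, whose radius of convergence may be zero.

The *simply generated tree* $T_n$ is a plane tree with $n$ vertices, chosen with probability proportional to $\prod_v w_{\deg v}$, where $\deg v$ is the number of children of $v$. Replacing $w_k$ by the *equivalent* weights $ab^kw_k$, with $a,b>0$, does not change its law. If $w$ is a probability distribution, $T_n$ is a Galton–Watson tree conditioned on its size.

Aldous [4] and Duquesne [9] proved the following. If $w$ is a critical (mean one) law in the domain of attraction of a stable law of index $\alpha\in(1,2]$, then the rescaled contour process of $T_n$ converges to the excursion coding the $\alpha$-stable tree.

In the other direction, scaling limits are known not to exist for certain regularly varying laws, subcritical [15] or of Cauchy type [16]. Stable trees have also been characterized among self-similar fragmentation trees [12]. To my knowledge, no converse was known for general weights.

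Say that three distinct leaves *form a star* if the three pairs have the same most recent common ancestor. Let $p_n$ be the probability that three uniformly chosen distinct leaves of $T_n$ form a star. Trees with fewer than three leaves contribute zero.

**Theorem 1.** *The following are equivalent.*

* (a) *For some $b_n>0$, $T_n/b_n$ converges to a nontrivial limit.*
* (b) *For some $b_n>0$, the contour process of $T_n$, with time rescaled to $[0,1]$ and values divided by $b_n$, converges in law in $C[0,1]$ to a process that is not almost surely zero.*
* (c) *$p_n$ converges to some $p<1$.*
* (d) *$w$ is equivalent to a critical law in the domain of attraction of a stable law of index $\alpha\in(1,2]$.*

*In that case $\alpha=(2+p)/(1+2p)$, and the limit in (a) is a constant multiple of the $\alpha$-stable tree.*

The implication (d)⇒(b) is Duquesne's theorem. The implications (a)⇒(c)⇒(d) are new.

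For a critical offspring variable $\xi$, consider the Feller-type condition
$$\limsup_{x\to\infty}\frac{x\,E[\xi;\ \xi>x]}{E[\xi^2;\ \xi\le x]}<\infty. \tag{F}$$
It requires no regular variation. For example, it holds if $P(\xi>x)\asymp x^{-\alpha}$ with $1<\alpha<2$.

**Theorem 2.** *The following are equivalent.*

* (a) *For some $b_n>0$, $(T_n/b_n)$ is tight and has no trivial subsequential limit.*
* (b) *$\limsup p_n<1$.*
* (c) *$w$ is equivalent to the law of a critical $\xi$ satisfying (F).*

*If $\Phi$ has positive radius of convergence, as it does for every offspring distribution, these are also equivalent to:*

* (d) *$\mathrm{Ht}(T_n)\,\mathrm{Wd}(T_n)/n$ is tight.*

*Under (c), define $a_n$ by $nE\min(\xi/a_n,\xi^2/a_n^2)=1$. One can then take $b_n=n/a_n$, and $\mathrm{Ht}(T_n)\asymp_P n/a_n$, $\mathrm{Wd}(T_n)\asymp_P a_n$.*

Donderwinkel and Khanfir [8] proved that height times width is always $O(n\log n)$ in probability. They asked for which offspring distributions it has order $n$. Theorem 2 answers that question.

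### 1.2 Prescribed degrees

Let $d=(d_1\ge\dots\ge d_n)$ be nonnegative integers with sum $N=n-1\ge1$. Let $T_d$ be a uniform plane tree with these degrees, and let $n_0$ be its number of leaves. For $0\le x\le N$, set
$$r(x)=\sum_i\min\Big(1,\frac{d_ix}N\Big),\qquad \Psi(x)=1+\frac xN\sum_i(d_i-1)_+\min\Big(1,\frac{d_ix}N\Big),$$
and define
$$x_0=N,\qquad x_{j+1}=\tfrac12r(x_j),\qquad \kappa_j=\frac{x_j}{\Psi(x_j)}.$$

**Theorem 3.** *There are universal constants $c,C>0$ such that, for every $d$,*
$$c\sum_{j:\,x_j\ge1}\kappa_j\ \le\ E\,\mathrm{Ht}(T_d)\ \le\ C\sum_{j:\,x_j\ge1}\kappa_j .$$
*Moreover, with $I=\int_0^Ndx/\Psi(x)$, we have $cI-C\log n\le E\,\mathrm{Ht}(T_d)\le CI$.*

The best previous general upper bounds are in [2, 5]. The bound $CI$ follows from the tail bound of Blanc-Renaudie [5], who conjectured that his bound is optimal up to constants and additive logarithmic terms. Theorem 3 confirms this for the expected height, and its first formula has no logarithmic error.

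When $n_0\ge2$, put $\sigma^2=\sum d_i(d_i-1)$ and $\ell=N/\sigma$.

We recall the inhomogeneous continuum random tree $\mathcal T^\theta$ [6], in the form used in [5]. Let $\theta_1\ge\theta_2\ge\dots\ge0$ and $\theta_0^2=1-\sum_{i\ge1}\theta_i^2\ge0$. Take independent exponential variables $e_i$ of rates $\theta_i$. Given these, take a Poisson process $(\zeta_k,z_k)_{k\ge1}$ on $\{(y,z):0\le z\le y\}$ with intensity $dy\otimes(\theta_0^2dz+\sum_{i\ge1}\theta_i\delta_{e_i})$, ordered so that $0=\zeta_0<\zeta_1<\cdots$. Start from $[0,\zeta_1]$, glue each $(\zeta_k,\zeta_{k+1}]$ at $z_k$, and take the completion. Let $\mathcal T_k^\theta$ be the union of the first $k$ segments.

**Theorem 4.** *Consider any sequence of degree sequences with $n_0\to\infty$. Then $T_d/b_n$ converges to a nontrivial limit if and only if $\ell/b_n\to\lambda$ for some $\lambda\in(0,\infty)$, each $d_i/\sigma$ converges to some $\theta_i$, and*
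$$\lim_{y\to\infty}\limsup_{n\to\infty}\ \frac1\ell\sum_{j:\,x_j>y\ell}\kappa_j=0. \tag{G}$$
*The limit is then $\lambda\mathcal T^\theta$, and $\mathrm{Ht}(\mathcal T^\theta)$ has the law of $\sum_{k\ge1}(\zeta_k-\zeta_{k-1})/k$.*

Blanc-Renaudie [5] proved convergence under the condition obtained by replacing the sum in (G) by $\int_{y\ell}^Ndx/\Psi(x)$. That condition is not necessary. With $M\to\infty$ internal vertices, all of degree $k$, it fails when $\log k\gg\sqrt M$, while (G) holds.

### 1.3 Method and quoted results

We read one random permutation through two different bijections. One builds the tree branch by branch, and the other describes the repeated erasure of its leaves. Comparing them shows that the unmeasured GH limit determines $\lim p_n$. A convolution inequality then forces criticality, and a differential equation forces regular variation.

Besides Duquesne's theorem, the Foata–Fuchs bijection and textbook facts, we use the following.

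**(Q1)** [13, Theorems 7.11–7.12]. For every $w$ there is an offspring law $\pi$ with $\pi_0>0$ and the following property. For each finite tree $t$, the proportion of vertices of $T_n$ whose subtree of descendants is $t$ converges in probability to the $\pi$-Galton–Watson probability of $t$. If $\Phi$ has positive radius of convergence, $\pi$ is equivalent to $w$. In particular $n_0/n\to\pi_0$ in probability, and if the radius is positive then $\mathrm{Ht}(T_n)\to\infty$ in probability.

**(Q2)** (The Bernoulli–Laplace spectral gap [7].) If $A$ is a uniform $m$-subset of an $N$-set, then for every function $f$,
$$\operatorname{Var}f(A)\le\frac1N\,E\sum_{s\in A,\ s'\notin A}\big(f(A)-f(A\cup\{s'\}\setminus\{s\})\big)_+^2 .$$

**(Q3)** [5, Section 2]. Suppose $n_0\to\infty$, $d_1/n\to0$ and $d_i/\sigma\to\theta_i$ for all $i$. Then the cut and glue points of the line-breaking construction below, divided by $\ell$, converge jointly in law to $(\zeta_k,z_k)$. In the notation below, $(Y_k/\ell)_{k\ge1}\to(\zeta_k)_{k\ge1}$ and $F_k/\ell\to\mathcal T_k^\theta$.

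**(Q4)** [18]. Suppose that all positive powers of the modulus of an infinitely divisible characteristic function are integrable. Then the zero set of the continuous density is empty or a closed half-line.

## 2. Two codes

Fix $d$. Vertex $i$ *owns* the $d_i$ *slots* $(i,1),\dots,(i,d_i)$. A *$d$-tree* is a rooted tree on $\{1,\dots,n\}$ in which the children of $i$ occupy the slots of $i$, one each. Forgetting the labels of a uniform $d$-tree gives $T_d$.

Let $s_1,\dots,s_N$ be a uniform ordering of the slots, and let $A_j$ be the owner of $s_j$. For $1\le m\le N$, put
$$R(m)=\#\{A_1,\dots,A_m\},\qquad L(m)=m+1-R(m).$$
Both are nondecreasing, with $L(1)=1$ and $L(N)=n_0$. For $0\le k<n_0$ let $Y_k=\min\{m:L(m)=k+1\}$. For $k\ge n_0$ let $Y_k=N+1$.

### 2.1 Line-breaking

Take $A_1$ as the root. For $j=1,\dots,N$, put $A_{j+1}$ in the slot $s_j$ if $j<N$ and $A_{j+1}\notin\{A_1,\dots,A_j\}$. Otherwise put the smallest unused leaf there. This is the Foata–Fuchs bijection from orderings to $d$-trees (see [1, 5]).

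The subtree $F_k$ spanned by the root and the first $k$ leaves is built from $s_1,\dots,s_{Y_k-1}$. Given the set $\Sigma_k=\{s_1,\dots,s_{Y_k-1}\}$, the order of its elements is uniform. So, given $\Sigma_k$, the tree $F_k$ is uniform among trees with these slots and leaves.

Let $p(d)$ be the probability that three given leaves form a star. By symmetry, it does not depend on which leaves are given.

**Lemma 1.** (i) *If $n_0\ge4$, then $E[Y_2/Y_3]=\frac45-\frac1{20}p(d)$.*

(ii) *If $3\le k<n_0$, there is an event of probability at least $1-k^3(1-p(d))$ conditionally on which $Y_j=g_0+\dots+g_j$ for $1\le j\le k$, where $g_0,\dots,g_k$ are positive and exchangeable.*

*Proof.* (i) Condition on $\Sigma_3$. Call a slot of $\Sigma_3$ shared if its owner owns another slot of $\Sigma_3$. There are three shared slots if the first three leaves form a star, and four otherwise. The last shared slot is at position $Y_2$. The maximum of a uniform $i$-subset of $\{1,\dots,Y_3-1\}$ has mean $iY_3/(i+1)$. Hence $E[Y_2/Y_3]=\frac34p(d)+\frac45(1-p(d))$.

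(ii) Take the event that all triples among the first $k$ leaves form stars. Equivalently, one vertex owns $k$ slots of $\Sigma_k$. Given $\Sigma_k$, their positions form a uniform $k$-subset of $\{1,\dots,Y_k-1\}$. The last $k-1$ of these positions are $Y_1,\dots,Y_{k-1}$, and the $k+1$ gaps of the subset are exchangeable. ∎

### 2.2 Leaf erasure

The second bijection is a version of one of Neville's codes [17].

Let $t$ be a $d$-tree of height $H$. The *rank* of a vertex is the height of its subtree of descendants. For $0\le h\le H$, let $t^{(h)}$ be the subtree of vertices of rank at least $h$, and let $m_h$ be its number of edges. List the non-root vertices by decreasing rank, breaking ties by label. The *code* of $t$ is the list of the slots they occupy.

**Lemma 2.** *The code is a bijection from $d$-trees to orderings of the slots. For $h<H$, the tree $t^{(h)}$ has $L(m_h)$ leaves, and*
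$$m_0=N,\qquad m_{h+1}=R(m_h)-1=m_h-L(m_h),\qquad m_H=0. \tag{1}$$

*Proof.* The tree $t^{(h)}$ uses the slots $s_1,\dots,s_{m_h}$. Their owners are its non-leaf vertices, which are exactly the vertices of $t^{(h+1)}$. This gives (1) and the number of leaves.

Conversely, given an ordering, define $m_0>m_1>\dots>m_H=0$ by (1). Let $\mathcal V_0=\{1,\dots,n\}$ and $\mathcal V_{h+1}=\{A_1,\dots,A_{m_h}\}$. These sets decrease, and $|\mathcal V_h|=m_h+1$. Put the elements of $\mathcal V_h\setminus\mathcal V_{h+1}$, in label order, in the slots $s_j$ with $m_{h+1}<j\le m_h$.

Each such vertex gets a parent in $\mathcal V_{h+1}$. The result is therefore a tree, rooted at the single element of $\mathcal V_H$. By induction, its vertices of rank at least $h$ form $\mathcal V_h$. So the two maps are inverse to each other. ∎

From now on $T_d$ is the tree with code $(s_j)$, and $H$ is its height. We call $\{m_0,\dots,m_{H-1}\}$ the *orbit*. It has $H$ points.

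For a compact metric space $(X,\delta)$ with root $o$, let $\beta_1=\max_u\delta(o,u)$. For $k\ge2$, let
$$\beta_k=\max_{u_1,\dots,u_k}\ \min_{i\ne j}\ \tfrac12\big(\delta(o,u_i)-\delta(o,u_j)+\delta(u_i,u_j)\big).$$
These functionals are homogeneous, GH-Lipschitz and nonincreasing in $k$. The quantity being minimized is at most $\delta(u_i,u_j)$, so $\beta_k\downarrow0$ by compactness.

Put $\Gamma_k=\sum_{i\le k}(\beta_i-\beta_{k+1})$ and $\Gamma_0=0$. Then $\Gamma_k-\Gamma_{k-1}=k(\beta_k-\beta_{k+1})\ge0$, and so
$$\beta_1=\sum_{k\ge1}\frac{\Gamma_k-\Gamma_{k-1}}k. \tag{2}$$

**Lemma 3.** *For $k\ge1$, we have $\beta_{k+1}(T_d)=\#\{h:m_h\ge Y_k\}$ and $\Gamma_k(T_d)=m_{\beta_{k+1}}$. Moreover,*
$$Y_k-k-1\le\Gamma_k(T_d)\le Y_k-1. \tag{3}$$

*Proof.* In a tree, the quantity being minimized is the distance from $u_i$ to the most recent common ancestor of $u_i$ and $u_j$. So, for $i\ge2$ and integer $h\ge0$, we have $\beta_i>h$ exactly when there are $i$ pairwise incomparable vertices of rank at least $h$. This means that $T_d^{(h)}$ has at least $i$ leaves.

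Hence $\beta_i=\#\{h<H:L(m_h)\ge i\}$, and this also holds for $i=1$. The first claim follows. With $h=\beta_{k+1}$, (1) gives
$$m_h=\sum_{h\le g<H}L(m_g)=\sum_i(\beta_i-h)_+=\Gamma_k .$$
We have $m_h<Y_k$. If $h\ge1$, then $m_h=R(m_{h-1})-1\ge R(Y_k)-1=Y_k-k-1$. If $h=0$, then $m_h=N=Y_k-1$. ∎

## 3. The height: proof of Theorem 3

In Sections 3 and 4, $c$ and $C$ denote universal positive constants.

The functions $r$ and $\Psi$ are nondecreasing. Termwise comparison gives
$$r(x)\le x\le r(x)+\Psi(x),\qquad \Psi(x)\le1+x,\qquad \Psi(\lambda x)\le\lambda^2\Psi(x)\quad(\lambda\ge1). \tag{4}$$
Thus $x_{j+1}\le x_j/2$. When $x_j\ge1$, we also have
$$\tfrac12\le\kappa_j\le1+\frac{2x_{j+1}}{\Psi(x_j)},\qquad \kappa_{j+1}\le16\kappa_j. \tag{5}$$
Only the last inequality needs comment. If $4x_{j+1}>x_j$, it follows from $\Psi(x_{j+1})\ge\Psi(x_j)/16$. Otherwise
$$16\Psi(x_{j+1})\ge\Psi(4x_{j+1})\ge4x_{j+1}-r(x_j)=2x_{j+1},$$
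so $\kappa_{j+1}\le8\le16\kappa_j$.

**Lemma 4.** *For integers $1\le m\le N$:*

1. *$(1-e^{-1})r(m)\le ER(m)\le r(m)$, $\ c\Psi(m)\le EL(m)\le C\Psi(m)$, and $EL(m)\le1+(m\sigma/N)^2$.*
2. *$\operatorname{Var}R(m)\le ER(m)$ and $\operatorname{Var}L(m)\le2EL(m)$.*
3. *$E[1/L(m)]\le3/EL(m)$.*
4. *If $X\ge0$, $EX\le a$ and $\operatorname{Var}X\le2a$, then $E[X/L(m)]\le6a/EL(m)+\frac12$.*

*Proof.* (1) Let $B_i$ be the number of slots of $i$ among $s_1,\dots,s_m$. Then $R(m)=\sum\mathbf 1_{B_i\ge1}$ and $L(m)=1+\sum(B_i-1)_+$. The bounds on $ER$ follow from
$$1-e^{-d_im/N}\le P(B_i\ge1)\le\min(1,d_im/N).$$
Next, $(B_i-1)_+$ is within a factor two of $B_i\mathbf 1_{B_i\ge2}$. For $m,d_i\ge2$, condition on a given slot being chosen and apply the same bounds to the other slots. This gives
$$E[B_i;B_i\ge2]\asymp\frac{d_im}N\min\Big(1,\frac{(d_i-1)(m-1)}{N-1}\Big)\asymp\frac{(d_i-1)m}N\min\Big(1,\frac{d_im}N\Big).$$
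For $m=1$, use $L(1)=1$ and $\Psi(1)\le2$. The last bound follows from $(B_i-1)_+\le B_i(B_i-1)$.

(2) Apply (Q2). A swap changes $R$ and $L$ by at most one. It can decrease $R$ only if the removed slot is the only chosen slot of its owner, and there are at most $R$ such slots. It can decrease $L$ only if the removed slot is one of the others, and there are at most $2(L-1)$ of those.

(3) If $Z\ge1$ has mean $z$, the identity $\frac1Z=\frac1z-\frac{Z-z}{z^2}+\frac{(Z-z)^2}{z^2Z}$ gives
$$E[1/Z]\le1/z+\operatorname{Var}(Z)/z^2. \tag{6}$$
Apply this to $L(m)$.

(4) We have $X/L(m)\le2a/L(m)+(X-2a)_+$ and $(X-2a)_+\le(X-EX)^2/(4a)$. ∎

Let $V_j$ be the number of orbit points in $(x_{j+1},x_j]$, and $V_j'$ the number in $(x_{j+1}/2,x_j]$. Each point is counted by at most two of the $V_j'$.

**Lemma 5.** (i) *If $x_j\ge1$, then $EV_j\le C\kappa_j$.*

(ii) *There is a universal $C_0$ such that, for any set $\mathcal J$ of indices $j$ with $x_{j+1}\ge C_0$,*
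$$P\Big(\sum_{j\in\mathcal J}V_j'\ge c\sum_{j\in\mathcal J}\kappa_j\Big)\ge\frac13 .$$

*Proof.* (i) All the points counted by $V_j$, except the largest, are smaller than $R(\lfloor x_j\rfloor)$. From each of them the orbit makes a step of length at least $L(\lceil x_{j+1}\rceil)$. Hence
$$V_j\le1+R(\lfloor x_j\rfloor)/L(\lceil x_{j+1}\rceil).$$
Lemma 4 with $a=2x_{j+1}$ gives $EV_j\le C(1+\kappa_{j+1})$. Conclude by (5).

(ii) The largest orbit point not exceeding $x_j$ is at least $R(\lceil x_j\rceil)-1$. Also $ER(\lceil x_j\rceil)\ge\frac54x_{j+1}$. If $C_0$ is large, Chebyshev's inequality shows that the orbit meets $[x_{j+1},x_j]$ with probability at least $3/4$.

By Markov's inequality, $L(\lfloor x_j\rfloor)\le C\Psi(x_j)$ with probability at least $3/4$. This bounds all the steps made from points not exceeding $x_j$. So, on an event $\mathcal E_j$ of probability at least $1/2$,
$$V_j'\ge\max\Big(1,\frac{x_{j+1}}{2C\Psi(x_j)}\Big)\ge c\kappa_j,$$
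where the last step uses (5). The variable $\sum_{\mathcal J}\kappa_j\mathbf 1_{\mathcal E_j}/\sum_{\mathcal J}\kappa_j$ lies in $[0,1]$ and has mean at least $1/2$. It is therefore at least $1/4$ with probability at least $1/3$. ∎

*Proof of Theorem 3.* Since $H=\sum_{j:x_j\ge1}V_j$, the first upper bound follows from Lemma 5(i). By (5), the indices with $x_j\ge1$ and $x_{j+1}<C_0$ contribute at most a universal constant to $\sum\kappa_j$. Since $H\ge1$ and $2H\ge\sum V_j'$, Lemma 5(ii) gives the matching lower bound.

For the second statement, let $J=\sum_{m=1}^N1/L(m)$. Lemma 4 and Jensen's inequality give $EJ\asymp I$. So it suffices to show that $H\le J$ and $E(J-H)\le C\log n$.

Let $m^+$ be the smallest orbit point that is at least $m$. By (1), $H=\sum_{m=1}^N1/L(m^+)\le J$.

Put $L(m)=L(N)$ for $m>N$. Fix a power of two $M\le N$, and let $\Lambda=L(4M)$. We claim that the integers $m\in[M,2M)$ contribute at most $\Lambda/L(M)$ to $J-H$. This is clear if $\Lambda\ge M$.

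Suppose $\Lambda<M$. An orbit point above $4M$ has a successor at least $R(4M)-1=4M-\Lambda>m$. So $m^+\le4M$, and hence $m^+<m+\Lambda$. The contribution is then at most
$$\sum_{m\ge M}\Big(\frac1{L(m)}-\frac1{L(m+\Lambda)}\Big)\le\frac\Lambda{L(M)},$$
which proves the claim. By Lemma 4 and (4), $E[\Lambda/L(M)]\le C$. Summing over $M$ finishes the proof. ∎

## 4. Compactness, and proof of Theorem 4

In the next two lemmas the degree sequences may be random, and we assume that $n_0\to\infty$ in probability. Since $\sigma^2\ge2(n_0-1)$, also $\sigma\to\infty$ in probability. Consider the condition
$$\lim_{k\to\infty}\limsup_{n\to\infty}P\big(\beta_k(T_d)>\varepsilon b_n\big)=0\quad\text{for all }\varepsilon>0. \tag{T}$$

**Lemma 6.**

1. *$Y_k\asymp_P\ell$ for each $k\ge1$.*
2. *$(T_d/b_n)$ is tight if and only if $b_n\to\infty$, $\ell/b_n$ is tight, and (T) holds.*
3. *If $T_d/b_n\to X$, then $(Y_k/b_n)_{k\ge1}\to(\Gamma_k(X))_{k\ge1}$ in law. Moreover, $X$ is trivial if and only if $\ell/b_n\to0$ in probability.*

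*Proof.* (1) Condition on $d$, and let $k<n_0$ and $0<y\le\sigma$. Lemma 4(1) and Markov's inequality give
$$P(Y_k\le y\ell)\le y^2/k. \tag{7}$$
Since $d_i\le\sqrt2\sigma$, for $y\ge1$ we have
$$\Psi(y\ell)\ge\frac y\sigma\sum_i(d_i-1)_+\frac{d_i}{\sqrt2\sigma}=\frac y{\sqrt2}.$$
Lemma 4(3) then gives $P(Y_k>\lceil y\ell\rceil)=P(L(\lceil y\ell\rceil)\le k)\le Ck/y$.

(2) Assume tightness. Then $b_n\to\infty$, since distinct vertices are at distance at least one. By (3) and part 1, $\ell/b_n$ is tight. Condition (T) holds because $\beta_k\downarrow0$ uniformly on GH-compact sets.

Conversely, by Lemma 3, $T_d$ lies within distance $\beta_{k+1}$ of a rooted subtree with fewer than $Y_k$ edges. Following the contour of this subtree, we can cover it by at most $1+2Y_k/u$ balls of any integer radius $u\ge1$. So the height and every covering number of $T_d/b_n$ are tight. Gromov's compactness criterion gives tightness.

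(3) The convergence follows from (3), the continuity of $\Gamma_k$, and $b_n\to\infty$. By (2), $X$ is a point exactly when all $\Gamma_k(X)$ vanish. Now use part 1. ∎

The next lemma says that if almost all triples are stars, the height is much larger than the typical distance.

**Lemma 7.** *Suppose $Ep(d)\to1$. Let $c_n$ be a function of $n$ and $d$ such that $c_n\to\infty$ in probability and $H/c_n$ is tight. Then $\ell/c_n\to0$ in probability.*

*Proof.* Put $\Delta_j=Y_j-Y_{j-1}$ and $\epsilon_n=E\min(1,\Delta_2/c_n)$. Fix $k\ge3$. By Lemma 1(ii),
$$E\min(1,\Delta_j/c_n)=\epsilon_n+o(1)\quad(2\le j\le k),\qquad E\min(1,Y_1/c_n)\le2\epsilon_n+o(1).$$
By (2) and (3), $\sum_{j=2}^k\Delta_j/j\le H+O_k(1)$. Average over $2\le j\le k$ with weights $1/j$, and write $h_k=\sum_{j=2}^k1/j$. This gives
$$\epsilon_n\le E\min\Big(1,\frac{H+O_k(1)}{h_kc_n}\Big)+o(1).$$
Let $n\to\infty$ and then $k\to\infty$. Since $h_k\to\infty$, we get $\epsilon_n\to0$. So $Y_1/c_n\to0$ in probability, and Lemma 6(1) concludes. ∎

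*Proof of Theorem 4.* The degree sequences are now deterministic. Note that (G) implies $\ell\to\infty$, because $x_0=\sigma\ell$ and $\kappa_0\ge\frac12$. Then $d_1/n\le\sqrt2/\ell\to0$.

*Step 1. If $\ell\to\infty$, then (G) is equivalent to (T) with $b_n=\ell$.*

On the event $\{Y_k>y\ell\}$, Lemma 3 gives $\beta_{k+1}\le\sum_{j:x_j>y\ell}V_j$. So (G) implies (T), by Lemma 5(i) and (7).

Conversely, assume (T) and fix $\varepsilon>0$. Choose $k$, and then $y$, so that for large $n$
$$P(\beta_{k+1}\le\varepsilon\ell,\ Y_k\le y\ell)\ge\tfrac34 .$$
Let $\mathcal J=\{j:x_{j+1}\ge2y\ell\}$. On this event, $\sum_{\mathcal J}V_j'\le2\beta_{k+1}\le2\varepsilon\ell$. Lemma 5(ii) therefore gives $\sum_{\mathcal J}\kappa_j\le C\varepsilon\ell$ for large $n$.

At most one index $j\notin\mathcal J$ has $x_j>8y\ell$. For that index $r(x_j)<x_j/2$, so $\kappa_j\le2$ by (4). This proves (G).

*Step 2. Sufficiency.*

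Assume (G) and $d_i/\sigma\to\theta_i$. By Step 1 and Lemma 6, $(T_d/\ell)$ is tight. Let $T^{[k]}=T_d^{(\beta_{k+1})}$. It has $m=\Gamma_k$ edges, and its code is $(s_1,\dots,s_m)$. We show that $T^{[k]}/\ell\to\mathcal T_k^\theta$.

For each $m$, the event $\{\Gamma_k=m\}$ depends only on $(s_{m+1},\dots,s_N)$. Condition on $m$ and on this list. These data determine $\Sigma_k$ and the vertex set of $T^{[k]}$, and they leave the order of the first $m$ slots uniform. By Lemma 2, $T^{[k]}$ is conditionally uniform among trees with its vertices and slots.

By (3) and (Q3), $Y_{k-1}\le m<Y_k$ with probability tending to one. In that case $T^{[k]}$ has $k$ leaves, and $\Sigma_k$ consists of its slots together with at most $k$ further slots having distinct new owners. Insert these owners one at a time as vertices with one child, each at a uniform position (on an edge, or as a new root).

Each insertion preserves uniformity. So, given $\Sigma_k$, the result has the law of $F_k$, up to the labels of the leaves. Distances have changed by at most $k$. By (Q3), $T^{[k]}/\ell\to\mathcal T_k^\theta$.

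The GH distance from $T_d$ to $T^{[k]}$ is at most $\beta_{k+1}$. By (T), every subsequential limit $X$ of $T_d/\ell$ is therefore the limit in law of $\mathcal T_k^\theta$ as $k\to\infty$. The packing numbers of the trees $\mathcal T_k^\theta$ are thus tight. They increase with $k$, so they are almost surely bounded. Hence $\mathcal T^\theta$ is compact and $X$ has its law.

Finally, Lemma 6(3) and (Q3) show that $(\Gamma_k(\mathcal T^\theta))_k$ has the law of $(\zeta_k)_k$. The formula for the height follows from (2).

*Step 3. Necessity.*

Let $T_d/b_n\to X$, with $X$ nontrivial. Lemma 6, applied along subsequences, shows that $\ell\asymp b_n\to\infty$ and that (T) holds. Step 1 gives (G).

Let $(\lambda,\theta)$ be any subsequential limit of $(\ell/b_n,(d_i/\sigma)_i)$. Then $\Gamma_1(X)$ has the law of $\lambda\zeta_1$. From the definition of $\zeta_1$,
$$P(\zeta_1>t)=e^{-\theta_0^2t^2/2}\prod_{i\ge1}(1+\theta_it)e^{-\theta_it}.$$
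This is an entire function of $t$ with expansion $1-t^2/2+O(t^3)$. So the law of $\Gamma_1(X)$ determines $\lambda$ through the quadratic term, and then $\theta$ through the zeros. The subsequential limit is therefore unique. ∎

## 5. From stars to the offspring law

We return to $T_n$. Conditionally on its degree sequence $D_n$, it has the law of $T_{D_n}$, and $p_n=Ep(D_n)$. By (Q1), Lemmas 6 and 7 apply. From now on the positive constants $c$ and $K$ may depend on $w$.

Let $Z_n$ be the total weight of the trees of size $n$. The formal series $f(z)=\sum Z_nz^n$ satisfies $f=z\Phi(f)$. Put $U=1/(1-z\Phi'(f))$. This series counts an ancestral line together with the subtrees hanging from it.

Let $P_1$ and $P_2$ be the series of trees with one marked leaf and with an ordered pair of distinct marked leaves. Let $S$ and $B$ be the series of trees with an ordered triple of distinct marked leaves that does, or does not, form a star. Decomposing along the spanned subtree gives
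$$P_1=w_0zU,\quad P_2=Uz\Phi''(f)P_1^2,\quad S=Uz\Phi'''(f)P_1^3,\quad B=3Uz\Phi''(f)P_1P_2. \tag{8}$$
Write $t_n,u_n,v_n$ for the coefficients of $P_2,S,B$. Since $n_0/n\le1$ and $n_0/n\to\pi_0>0$ in probability,
$$t_n\sim\pi_0^2n^2Z_n,\qquad u_n+v_n\sim\pi_0^3n^3Z_n,\qquad \frac{u_n}{u_n+v_n}=p_n+o(1). \tag{9}$$

**Proposition 8.** *If $\limsup p_n<1$, then $w$ is equivalent to a critical law.*

*Proof.* By (8), $P_1B=3P_2^2$. Also $P_1\ge w_0z$ coefficientwise. By (9), $nt_n\le Kv_n$ for large $n$. So there are $K$ and $n_*$ such that
$$t_n\le\frac Kn\sum_{i+j=n+1}t_it_j\qquad(n>n_*).$$
Since $t_0=t_1=t_2=0$, only indices $i,j<n$ contribute.

Let $\Pi_m(z)=\sum_{n\le m}t_nz^n$. For $M>m\ge n_*$ and $z>0$, we obtain
$$\Pi_M(z)\le\Pi_m(z)+\frac K{mz}\,\Pi_{M-1}(z)^2 .$$
By induction on $M$,
$$4K\Pi_m(z)\le mz\quad\Longrightarrow\quad P_2(z)\le2\Pi_m(z)<\infty. \tag{10}$$

Let $\rho$ be the common radius of convergence of $P_2$ and $f$. Since $\Pi_m(z)=O(z^3)$ near zero, (10) gives $\rho>0$. Choose $k\ge2$ with $w_k>0$. For $0<z<\rho$ we have $f\ge z(w_0+w_kf^k)$, so $\rho<\infty$ and $\tau=f(\rho)<\infty$.

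If $4K\Pi_m(\rho)<m\rho$ for some $m\ge n_*$, then (10) would apply at some $z>\rho$, which is impossible. Thus $\sum_{n\le m}t_n\rho^n\ge cm$ for all large $m$. By Kronecker's lemma, $\sum t_n\rho^n/n=\infty$. By (9), $f'(z)\to\infty$ as $z\uparrow\rho$.

Differentiating $f=z\Phi(f)$ gives $zf'\cdot(1-z\Phi'(f))=f$. Letting $z\uparrow\rho$, we get $\rho\Phi'(\tau)=1$ and $\rho\Phi(\tau)=\tau$. Hence $\mu_k=w_k\tau^k/\Phi(\tau)$ is a probability law with mean one. ∎

For a critical offspring variable $\xi$, put
$$M(x)=E[\xi^2;\ \xi\le x],\qquad G(x)=E[\xi\min(1,\xi/x)].$$
The function $G$ is absolutely continuous, with $G'(x)=-M(x)/x^2$ almost everywhere. Condition (F) says exactly that
$$xG(x)\le KM(x)\quad\text{for large }x. \tag{11}$$

**Proposition 9.** *If $\limsup p_n<1$, the critical law $\mu$ satisfies (F). If $p_n\to p<1$, then $\mu$ is in the domain of attraction of a stable law of index $\alpha=(2+p)/(1+2p)$.*

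*Proof.* Replace $w$ by $\mu$, so that $\rho=\tau=1$. As $z\uparrow1$, $y=f(z)$ increases to one and $B(z)\to\infty$. Put
$$g(y)=\Phi(y)-y\Phi'(y),\qquad Q(y)=g(y)/\Phi''(y).$$
Then $g'=-y\Phi''$ and $g(1-)=Q(1-)=0$. Since $z=y/\Phi(y)$ and $U=\Phi(y)/g(y)$, (8) gives $S/B=g\Phi'''/(3y\Phi''^2)$. Therefore
$$Q'(y)=-y\Big(1+3\frac{S(z)}{B(z)}\Big),\qquad -\frac{g'(y)}{g(y)}=\frac y{Q(y)}. \tag{12}$$

By (9), $S/B$ is bounded near $z=1$. So (12) gives $Q(1-s)\le Ks$ for small $s$. It follows that, for some $\delta>0$,
$$g(1-s/\lambda)\le\lambda^{-\delta}g(1-s)\qquad(\lambda\ge1,\ s\text{ small}).$$
As $s\downarrow0$,
$$g(1-s)=\int_{1-s}^1y\Phi''(y)\,dy\asymp1-\Phi'(1-s)=E\big[\xi(1-(1-s)^{\xi-1})\big]\asymp G(1/s),$$
where the last step uses $P(\xi\ge2)>0$. So there is a fixed $\lambda$ with $G(\lambda x)\le G(x)/2$ for all large $x$. Then
$$G(\lambda x)\le G(x)-G(\lambda x)=\int_x^{\lambda x}\frac{M(u)}{u^2}\,du\le\frac{M(\lambda x)}x ,$$
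which gives (11).

Now suppose $p_n\to p<1$. By (9) and $B(1-)=\infty$, we have $S/B\to p/(1-p)$. By (12),
$$Q(1-s)\sim\frac{1+2p}{1-p}\,s=\frac s{\alpha-1},\qquad s\frac{d}{ds}\log g(1-s)\to\alpha-1 .$$
So $g(1-s)$ is regularly varying at zero with index $\alpha-1$, and $\Phi''(1-s)=g(1-s)/Q(1-s)$ is regularly varying with index $\alpha-2$.

By Karamata's Tauberian theorem, $\sum_{k\le x}k(k-1)\mu_k$ is regularly varying with index $2-\alpha$. The same holds for $M(x)$, which exceeds it by $1+o(1)$. For a nonnegative variable, this is the criterion for the $\alpha$-stable domain of attraction [10, XVII.5]. ∎

## 6. Trees under condition (F)

**Proposition 10.** *Let $w=\mu$ be critical and satisfy (F). Let $a_n$ be as in Theorem 2, and let $b_n^*=n/a_n$. Then $\ell(D_n)\asymp_Pb_n^*$, and $(T_n/b_n^*)$ is tight.*

*Proof.* Put $q(x)=G(x)/x$, so that $nq(a_n)=1$. Then $a_n\to\infty$ and $b_n^*=1/G(a_n)\to\infty$. Both $P(\xi>x)$ and $M(x)/x^2$ are at most $q(x)$.

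By (11), $-xG'(x)/G(x)$ is bounded below by a positive constant for large $x$. So there is $\gamma>1$ with
$$q(\lambda x)\le K\lambda^{-\gamma}q(x)\qquad(\lambda\ge1,\ x\ge1/\pi). \tag{13}$$

*A local estimate.* Estimates of this kind go back to [11]; we prove the one we need. Let $\xi_i$ be independent with law $\mu$ and characteristic function $\chi$, and let $W_m=\sum_{i\le m}(\xi_i-1)$. For small $|u|$, (11) gives
$$1-|\chi(u)|^2\ge\mu_0E[1-\cos u\xi]\ge cu^2M(1/|u|)\ge c\,q(1/|u|).$$
By aperiodicity, $1-|\chi(u)|^2\ge c\,q(1/|u|)$ then holds for all $0<|u|\le\pi$. With (13), this gives
$$|\chi(u/a_n)|^n\le e^{-c|u|^\gamma}\qquad(1\le|u|\le\pi a_n). \tag{14}$$
By Fourier inversion, $\sup_kP(W_m=k)\le K/a_n$ for $m\ge n/3$.

For $\lambda\ge1$, split each $\xi_i$ according to whether it exceeds $\lambda a_n$, and centre both parts. This writes $W_n/a_n$ as a centred variable of variance at most $\lambda^2$, plus a variable of $L^1$ norm at most $2nG(\lambda a_n)/a_n\le K\lambda^{1-\gamma}$. So $W_n/a_n$ is uniformly integrable.

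Every subsequential limit of $W_n/a_n$ is therefore infinitely divisible with mean zero, and by (14) it satisfies the hypothesis of (Q4). It has a density and mean zero, so it charges both open half-lines. By (Q4), its density is positive at zero.

Along the subsequence, $a_nP(W_n=-1)$ converges to this positive value, by inversion and dominated convergence. Hence $P(W_n=-1)\ge c/a_n$ for all large $n$.

By the cycle lemma, $D_n$ has the law of $(\xi_1,\dots,\xi_n)$, sorted, given $W_n=-1$. Let $n'=\lceil n/2\rceil$. The conditional law of $(\xi_1,\dots,\xi_{n'})$ has density
$$\frac{P(W_{n-n'}=k)\big|_{k=-1-W_{n'}}}{P(W_n=-1)}\le K \tag{15}$$
with respect to its unconditional law. The same holds for the last $n'$ variables.

*The scale.* For $1\le x\le a_n$, let
$$\Xi(x)=1+\sum_{i\le n'}\min\big(1,(\xi_i-1)_+^2/x^2\big).$$
Unconditionally, its variance is at most its mean, and its mean is at least $cnq(x)$ by (11). So (6), (13) and (15) give
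$$E[1/\Xi(x)\mid W_n=-1]\le K(x/a_n)^\gamma. \tag{16}$$
If $\sigma\le\varepsilon a_n$, then $\Xi(\varepsilon a_n)\le2$. Thus $\limsup_nP(\sigma(D_n)\le\varepsilon a_n)\le K\varepsilon^\gamma$.

In the other direction, for $\lambda\ge1$,
$$P\Big(\sum_{i\le n'}\xi_i^2>\lambda^3a_n^2\Big)\le nP(\xi>\lambda a_n)+\frac{nM(\lambda a_n)}{\lambda^3a_n^2}\le\frac2\lambda .$$
Applying (15) to both halves, we conclude that $\sigma(D_n)\asymp_Pa_n$. Equivalently, $\ell(D_n)\asymp_Pb_n^*$.

*Tightness.* Termwise, $\Psi(m)\ge\Xi(n/m)$. So Lemma 4 and (16) give $E[1/L(m)]\le K(b_n^*/m)^\gamma$ for $b_n^*\le m\le N$.

By (1), the number of orbit points above $u$ is at most $1+\sum_{u<m\le N}1/L(m)$. For $u=yb_n^*$ with $y\ge1$, its expectation is at most $1+Ky^{1-\gamma}b_n^*$. On $\{Y_k>yb_n^*\}$, this number bounds $\beta_{k+1}$. By (7),
$$\lim_{k\to\infty}\limsup_{n\to\infty}P(Y_k\le yb_n^*)=0 .$$
Since $\gamma>1$, condition (T) follows, and Lemma 6(2) gives tightness. ∎

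## 7. Proofs of Theorems 1 and 2

*Proof of Theorem 2.*

(a)⇒(b). Suppose $p_n\to1$ along a subsequence. Pass to a further subsequence along which $T_n/b_n$ converges. Lemma 7 with $c_n=b_n$ gives $\ell/b_n\to0$ in probability. By Lemma 6(3) the limit is trivial, a contradiction.

(b)⇒(c). This follows from Propositions 8 and 9.

(c)⇒(a). Use Proposition 10 and Lemma 6(3), with $b_n=b_n^*$. Since $H\ge\Gamma_1\ge Y_1-2$, we also get $\mathrm{Ht}(T_n)\asymp_Pb_n^*$.

For (d), we first note that $\mathrm{Wd}(T_d)\asymp_P\sigma$ whenever $\sigma\to\infty$ (compare [8, Section 4]). The largest length of the breadth-first queue lies between Wd and 2Wd. The queue process is the Vervaat transform of the bridge whose increments are the numbers $d_i-1$ in uniform random order (see [3, Section 2]). So its maximum differs from the range of this bridge by $O(1)$.

We have $\sum(d_i-1)^2=\sigma^2+1$. By the limit theorem for exchangeable increments [14, Chapter 3], the bridges divided by $\sigma$ are tight, and every limit has quadratic variation one. Every limit thus has almost surely positive range, which proves the claim.

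It follows that $\mathrm{Ht}\cdot\mathrm{Wd}/n\asymp_PH/\ell$. So (c) implies (d), and also $\mathrm{Wd}(T_n)\asymp_Pa_n$.

Conversely, assume (d) and a positive radius of convergence. Then $H/\ell$ is tight, and $H\to\infty$ in probability by (Q1). So $\ell\to\infty$ in probability. If $p_n\to1$ along a subsequence, Lemma 7 with $c_n=\ell$ gives a contradiction. Hence (b) holds. ∎

*Proof of Theorem 1.* The implication (d)⇒(b) is [9, Theorem 3.1]. The implication (b)⇒(a) holds because the tree coded by an excursion depends continuously on that excursion. Propositions 8 and 9 give (c)⇒(d), with the stated value of $\alpha$.

It remains to prove (a)⇒(c). Let $T_n/b_n\to X$, with $X$ nontrivial. By Theorem 2, $\limsup p_n<1$, and $w$ is equivalent to a critical law satisfying (F). Proposition 10 gives $\ell(D_n)\asymp_Pb_n^*$. Lemma 6, applied along subsequences, then gives $b_n\asymp b_n^*$.

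Hence $Y_3\asymp_Pb_n$, and so $\Gamma_3(X)>0$ almost surely. By Lemma 1(i), Lemma 6(3) and the bound $Y_2/Y_3\le1$,
$$p_n=16-20\,E\Big[\frac{Y_2}{Y_3}\Big]+o(1)\ \longrightarrow\ 16-20\,E\Big[\frac{\Gamma_2(X)}{\Gamma_3(X)}\Big].$$
The limit is less than one because $\limsup p_n<1$. This proves (c).

Finally, under (d), $T_n$ converges to the $\alpha$-stable tree with Duquesne's normalization. Convergence of types for the height shows that $b_n$ is asymptotic to a constant multiple of that normalization. So $X$ is a constant multiple of the $\alpha$-stable tree. ∎
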